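# Sharp maximal estimates for the electromagnetic Kramers–Fokker–Planck operator, and a counterexample to the Helffer–Nier conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the maximal estimate of Helffer and Karaki with optimal exponents in all three growth hypotheses. In the scale-critical class we give a necessary and sufficient condition in terms of classical trajectories. A critical constant appears, which we compute in dimension one. We also prove a compactness criterion for the resolvent that is sharp in dimension at least two. The example showing its sharpness disproves the Helffer–Nier conjecture for general smooth potentials.

## 1. Introduction and results

Let $d\ge1$. Let $F:\mathbb R^d\to\mathbb R^d$ be locally Lipschitz, and let $B(x)$ be a locally bounded measurable field of real skew-symmetric matrices. Matrices carry the operator norm. On $L^2(\mathbb R^{2d})$ put
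$$X=v\cdot\nabla_x+(F+Bv)\cdot\nabla_v,\qquad P=X-\Delta_v+\tfrac14|v|^2,\qquad K=P-\tfrac d2 .$$
The operator of [HK] is the case $d\in\{2,3\}$, $F=-\nabla V$, with $B$ the matrix of the magnetic term. Set
$$\Lambda=\langle F\rangle^{1/3},\qquad \rho=(\Lambda^2+|v|^2)^{1/2},$$
$$\mathcal M(u)=\|\Lambda^2u\|+\|\langle D_x\rangle^{2/3}u\|+\|Xu\|+\sum_{|a|+|b|\le2}\|v^a\partial_v^bu\|.$$
The *maximal estimate* is
$$\mathcal M(u)\le C(\|Ku\|+\|u\|),\qquad u\in C_c^\infty(\mathbb R^{2d}).\tag{ME}$$

### Previous results

Consider the hypotheses
$$|D^2V|\lesssim\langle\nabla V\rangle^{s},\qquad |B|\lesssim\langle\nabla V\rangle^{\delta},\qquad |\nabla B|\lesssim\langle\nabla V\rangle^{\gamma}.$$
The maximal estimate holds in the following ranges.

| | $s$ | $\delta$ | $\gamma$ |
|---|---|---|---|
| Helffer–Karaki [HK] (without the $D_x$ term) | $<2/3$ | $0$ | $<1/3$ |
| Li–Zeng [LZ] | $\le2/3$ | $<2/3$ | $\le1/3$ |
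| This paper | $<4/3$, or $4/3$ with a bound on the constant | $\le2/3$ | $\le1$ |

The result of Li and Zeng is the best that I know of. For $2/3<s<4/3$, extending Li [L1], they control $\|\Lambda^2u\|$. In that range they gain fewer than $2/3$ derivatives in $x$ and do not obtain (ME).

For $B=0$, Li [L2] proved weaker weighted estimates and compactness under one-sided Hessian bounds, and Ben Said [BS] treated classes of polynomial and homogeneous potentials. Those hypotheses are not comparable with ours. The recent parametrix of [ABL] assumes a bounded Hessian.

### New results

Our structural hypothesis is that, for some constants $\kappa,\beta,C_0\ge0$,
$$\begin{gathered}|DF|\le\kappa|F|^{4/3}+C_0,\qquad |B|\le\beta|F|^{2/3}+C_0,\\ B=B_0+B_1,\qquad|\nabla B_0|\le C_0\langle F\rangle,\qquad |B_1|\le C_0 .\end{gathered}\tag{H}$$
Here $B_0$ and $B_1$ are skew-symmetric, $B_0$ is locally Lipschitz, and $B_1$ is only measurable.

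Let $X_0$ be $X$ with $B_0$ in place of $B$, and let $\Psi_s$ be the flow of $Y=\rho^{-2}X_0$. This flow is complete (see §5). Its orbits are the solutions of $\ddot x=F+B_0\dot x$, reparametrized by $ds=\rho^2dt$. Define
$$q=\frac{|v|^2}{4\rho^2},\qquad Q_s=\int_0^sq\circ\Psi_r\,dr,\qquad \Gamma_s=e^{-Q_s}\,\frac{\rho\circ\Psi_s}{\rho}.$$
Thus $\Gamma_s$ compares the growth of $\rho$ with the damping factor $\exp(-\frac14\int|v|^2dt)$.

**Theorem 1 (characterization).** Assume (H), with arbitrary constants.

(a) $\mathcal M(u)\le C(\|Pu\|+\|\Lambda^2u\|)$ for all $u\in C_c^\infty$.

(b) (ME) holds if and only if $\limsup_{\rho(z)\to\infty}\Gamma_T(z)<1$ for some $T>0$.

(c) If (ME) holds, the closure of $K$ has domain $\{u\in L^2:\mathcal M(u)<\infty\}$.

**Theorem 2 (explicit conditions).** Under (H), each of the following implies (ME).

1. $16\kappa^3+12\kappa\beta<9$.
2. $\beta=0$ and $\kappa<\sqrt3\cdot2^{-2/3}\approx1.091$.
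3. $d=1$ and $\kappa<3\cdot2^{-4/3}\approx1.191$.
4. $\langle F\rangle\asymp e^{\varphi}$ for a globally Lipschitz $\varphi$, for example $\langle F\rangle\asymp\langle x\rangle^m$.

If $s<4/3$, then $\kappa$ can be taken arbitrarily small, so case 1 gives the last row of the table. In particular, the bounded magnetic fields of [HK] need no regularity at all.

Write $Jv=(-v_2,v_1,0,\dots,0)$.

**Theorem 3 (sharpness).** (ME) fails in each of the following situations.

(a) For some smooth $F,B$ satisfying (H) with any prescribed $\kappa>0$, $\beta\ge0$ such that
$$\big(\tfrac{16}{27}\kappa^3\big)^2+\big(\tfrac43\kappa\beta\big)^2=1 .$$
If $\beta>0$ we require $d\ge2$. If $\beta=0$, so that $\kappa=3\cdot2^{-4/3}$, then $d$ is arbitrary, $F$ is a gradient and $B=0$.

(b) For $d\ge2$, $V=|x|^2/2$ and $B=\varepsilon\langle x_1\rangle^{\delta}J$, where $\varepsilon>0$ and $2/3<\delta\le1$. If $\delta=1$, the resolvent is not compact.

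(c) For $d\ge2$, $V=|x|^2/2$ and $B=\langle x_1\rangle^{\varepsilon}\sin(x_1x_2)J$, where $\varepsilon>0$. Here $|B|\le\langle F\rangle^\varepsilon$ and $|\nabla B|\lesssim\langle F\rangle^{1+\varepsilon}$.

So none of the exponents $4/3$, $2/3$, $1$ can be raised, and the constant for $d=1$ is exact. For $d\ge2$ and $\beta=0$, I only locate the best universal $\kappa$ between the constants in cases 2 and 3.

**Theorem 4 (compactness).** Suppose that $|F|\to\infty$, $|DF|=o(|F|^2)$ and $|B|=o(|F|)$ as $|x|\to\infty$. Then $\overline K$ has compact resolvent. Hypothesis (H) is not needed.

Helffer and Nier [HN, Conjecture 1.2] conjectured that, for $B=0$, $\overline K$ has compact resolvent if and only if the Witten Laplacian $-\Delta+\frac14|\nabla V|^2-\frac12\Delta V$ does. They proved the "only if" part. The converse is stated as open in [L2, LZ], and I know of no later resolution.

**Theorem 5 (counterexample).** For every $d\ge1$ there is $V\in C^\infty(\mathbb R^d)$, with $V-|x|^2/2$ bounded, such that the Witten Laplacian has compact resolvent but $\overline K$, with $B=0$, does not. If $d\ge2$ and $\varepsilon>0$, one can also arrange that $|\nabla V|\to\infty$ and $|D^2V|\le\varepsilon|\nabla V|^2+C$.

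By Theorems 3(b) and 5, neither $o(\cdot)$ in Theorem 4 can be replaced by a small constant when $d\ge2$. Theorem 5 does not address the conjecture restricted to polynomials.

## 2. Weighted energy estimates

In this section $F$ and $B$ need only be measurable and locally bounded. Unless stated otherwise, $u\in C_c^\infty(\mathbb R^{2d})$ throughout the paper.

The field $X$ is divergence free. For real, locally Lipschitz $\psi$, integration by parts gives
$$\operatorname{Re}\langle Pu,e^{2\psi}u\rangle=\|\nabla_v(e^\psi u)\|^2+\int\Big(\tfrac14|v|^2-X\psi-|\nabla_v\psi|^2\Big)e^{2\psi}|u|^2.\tag{1}$$
Taking $\psi=0$ and using $-\Delta_v+|v|^2/4\ge d/2$, we get
$$\|u\|^2+\|vu\|^2+\|\nabla_vu\|^2\lesssim\|Pu\|\,\|u\|\lesssim\|Pu\|^2.\tag{2}$$
In particular $\|Pu\|\asymp\|Ku\|+\|u\|$.

Next take $\psi=\log\langle v\rangle$. Since $Bv\cdot v=0$,
$$\|\nabla_v(\langle v\rangle u)\|^2+\tfrac14\||v|\langle v\rangle u\|^2\le\|Pu\|\,\|\langle v\rangle^2u\|+\int(|F||v|+1)|u|^2 .$$
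Using $|F||v|\le\frac18|v|^4+C|F|^{4/3}$, we obtain
$$\|\langle v\rangle^2u\|+\|\langle v\rangle\nabla_vu\|\le C\big(\|Pu\|+\||F|^{2/3}u\|\big),\tag{3}$$
with $C$ independent of $F$ and $B$.

**Lemma 6.** Suppose that a locally Lipschitz $\psi$ satisfies, for some $c,C>0$,
$$c\Lambda\le e^\psi\le C\rho,\qquad|\nabla_v\psi|\le C,\qquad \tfrac14|v|^2-X\psi\ge c\rho^2-C .$$
Then $\|\Lambda^2u\|\lesssim\|Pu\|$.

*Proof.* By (1),
$$\|\rho e^\psi u\|^2\lesssim(\|Pu\|+\|u\|)\,\|e^{2\psi}u\|\lesssim\|Pu\|\,\|\rho e^\psi u\|,$$
and $\Lambda^2\lesssim\rho e^\psi$. ∎

The next lemma extends [HK, Theorem 1.1] to our setting. It immediately implies Theorem 1(c).

**Lemma 7.** $\overline P$ is a bijection from its domain onto $L^2$, and $D(\overline P)=\{u\in L^2:Pu\in L^2\}$.

*Proof.* For $F=B=0$, $\overline K$ is maximally accretive [HN, Proposition 5.5], so $\overline P$ is onto.

Suppose $F,B$ are bounded, and let $P_t$ have fields $tF,tB$. By (2) and (3), $\|(P_1-P_0)u\|\le C\|P_tu\|$ uniformly for $t\in[0,1]$. The graph norms are therefore uniformly equivalent, and the method of continuity shows that $\overline{P_1}$ is onto.

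In general, let $f\in C_c^\infty$ and let $\zeta_R(x)=\zeta(x/R)$ be a standard cutoff. Define $P^R$ by setting the fields to zero outside $\operatorname{supp}\zeta_R$. Choose $g_R\in C_c^\infty$ with $\|P^Rg_R-f\|\le1/R$. By (2), $\|vg_R\|$ is bounded, so
$$P(\zeta_Rg_R)=\zeta_RP^Rg_R+(v\cdot\nabla\zeta_R)g_R\longrightarrow f .$$
Together with (2), this proves bijectivity.

Under $v\mapsto-v$, the formal adjoint of $P$ becomes an operator of the same form, so it also has dense range. Hence $P$ is injective on its maximal domain, which must then equal $D(\overline P)$. ∎

## 3. Proof of Theorem 1(a)

The proofs in [HK, LZ] freeze the coefficients. We freeze only the size of $\Lambda$, and then follow the scheme of Bouchut's commutator argument for the Kolmogorov equation [Bo].

We use a standard fact. If $m(\xi)$ is a symbol of order $\nu<1$ and $a(x)$ is bounded and Lipschitz, then
$$\|[m(D),a]\|_{L^2\to L^2}\le C_m\|\nabla a\|_\infty.\tag{4}$$
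Indeed, the convolution kernels $k_j$ of the dyadic pieces of $m$ satisfy $\int|x||k_j|\,dx\lesssim2^{j(\nu-1)}$ for $j\ge0$. Apply Schur's test to $k_j(x-y)(a(y)-a(x))$ and sum over $j$.

**Proposition 8.** Let $\lambda\ge1$, and let $F,B$ be Lipschitz with
$$|F|\lesssim\lambda^3,\qquad|DF|\lesssim\lambda^4,\qquad|B|\lesssim\lambda^2,\qquad|\nabla B|\lesssim\lambda^3 .$$
Put $S=(\lambda^6-\Delta_x)^{1/6}$. Then, uniformly in $\lambda$,
$$\|\Delta_vu\|+\|S^2u\|\lesssim E:=\|Pu\|+\lambda^2\|u\|.$$

*Proof.* Put $f=Xu-\Delta_vu$ and $N=E+\|Xu\|+\|\Delta_vu\|+\|S^2u\|$. By (2) and (3),
$$\|f\|+\|(\lambda+|v|)^2u\|+\|(\lambda+|v|)\nabla_vu\|\lesssim E.\tag{5}$$
Let $A=F+Bv$ and $T_j=S^{-2}\partial_{x_j}$. We have $|\nabla_xA|\lesssim\lambda^3(\lambda+|v|)$. Rescaling frequencies by $\lambda^3$ in (4) gives, for each fixed $v$, the following bounds on $L^2_x$:
$$\|[S^2,A_k]\|\lesssim\lambda^2(\lambda+|v|),\qquad\|[T_j,A_k]\|\lesssim\lambda(\lambda+|v|).\tag{6}$$

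*Step 1.* We have
$$\operatorname{Re}\langle f,S^2u\rangle=\|S\nabla_vu\|^2+\tfrac12\sum_k\langle[S^2,A_k]\partial_{v_k}u,u\rangle .$$
The last sum is $O(E^2)$ by (5) and (6). Hence $\|S\nabla_vu\|\lesssim(EN)^{1/2}$.

*Step 2.* The operator $G=\sum_jT_j\partial_{v_j}$ is symmetric, and $\|Gu\|\lesssim\|S\nabla_vu\|$. We use $2\operatorname{Re}\langle Xu,Gu\rangle=\langle[G,X]u,u\rangle$, where
$$[G,X]=-S^4+\lambda^6S^{-2}+\sum_{j,k}T_jB_{kj}\partial_{v_k}+\sum_{j,k}[T_j,A_k]\partial_{v_j}\partial_{v_k}.$$
Since $S\ge\lambda$, the last three terms contribute at most constant multiples of
$$\lambda^4\|u\|^2,\qquad\lambda\|\nabla_vu\|\,\|S^2u\|,\qquad\|\Delta_vu\|\,\|\lambda(\lambda+|v|)u\|.$$
Each is $O(EN)$. Therefore $\|S^2u\|^2\lesssim EN+N(EN)^{1/2}$.

*Step 3.* We have $[\partial_{v_j},X]=\partial_{x_j}+\sum_kB_{kj}\partial_{v_k}$. Since $B$ is skew-symmetric,
$$\|f\|^2=\|Xu\|^2+\|\Delta_vu\|^2+2\operatorname{Re}\langle\nabla_xu,\nabla_vu\rangle .$$
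By Plancherel's theorem and Step 1,
$$|\langle\nabla_xu,\nabla_vu\rangle|\le\|S^2u\|\,\|S\nabla_vu\|\lesssim N(EN)^{1/2}.$$

Altogether $N^2\lesssim EN+E^{1/2}N^{3/2}$, so $N\lesssim E$. ∎

Now assume (H). Then $|\nabla\Lambda|\lesssim\Lambda^2$. Choose $\phi\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\phi(t-j)=1$, and $\tilde\phi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $j\ge0$ put
$$\lambda_j=e^j,\qquad\phi_j=\phi(\log\Lambda-j),\qquad\tilde\phi_j=\tilde\phi(\log\Lambda-j),\qquad u_j=\phi_ju .$$
The cutoffs have bounded overlap, and their gradients are $O(\lambda_j)$.

The fields $\tilde\phi_jF$ and $\tilde\phi_jB_0$ satisfy the hypotheses of Proposition 8 with $\lambda=\lambda_j$, uniformly in $j$. Let $P_j,S_j$ be the corresponding operators. Then
$$P_ju_j=\phi_j(Pu-B_1v\cdot\nabla_vu)+(v\cdot\nabla\phi_j)u .$$
The proposition extends to $u_j$ by mollifying $\phi_j$. Summing squares and using (3),
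$$\begin{aligned}\sum_j\big(\|\Delta_vu_j\|^2+\|S_j^2u_j\|^2\big)&\lesssim\|Pu\|^2+\||v|\nabla_vu\|^2+\|\Lambda vu\|^2+\|\Lambda^2u\|^2\\&\lesssim\|Pu\|^2+\|\Lambda^2u\|^2 .\end{aligned}$$
This controls $\|\Delta_vu\|$.

The map $(g_j)\mapsto\sum\tilde\phi_jg_j$ is bounded from the norm $(\sum\|g_j\|^2)^{1/2}$ to $L^2$, and from the norm $(\sum\|S_j^3g_j\|^2)^{1/2}$ to $L^2_vH^1_x$. Since $u=\sum\tilde\phi_ju_j$, interpolation gives
$$\|\langle D_x\rangle^{2/3}u\|^2\lesssim\sum_j\|S_j^2u_j\|^2.$$
The remaining terms of $\mathcal M(u)$ are controlled by (3) and by $Xu=Pu+\Delta_vu-\frac14|v|^2u$. ∎

## 4. Proof of Theorem 2

By Theorem 1(a), it suffices to construct $\psi$ as in Lemma 6. We use a truncated, exponentiated version of the multiplier $\langle\nabla V\rangle^{-2/3}\nabla V\cdot v$ of [LZ]. We may assume $\kappa>0$.

For $R\ge1$ put
$$\mu=(R^2+|F|^2)^{1/6},\quad n=\frac F{\mu^{3}},\quad w=\frac v\mu,\quad t=|w|,\quad\theta=w\cdot n,\quad h=\frac{(DF)w}{\mu^4}.$$
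Note that $|n|\le1$. Given $\varepsilon>0$, for large $R$ hypothesis (H) gives
$$|h|\le(\kappa|n|^{4/3}+\varepsilon)t,\qquad \mu^{-2}|B|\le\beta+\varepsilon.$$
Direct differentiation yields
$$X\log\mu=\tfrac13\mu^2\,n\cdot h,\qquad X\theta=\mu^2\Big(|n|^2+\mu^{-2}Bw\cdot n+h\cdot\big(w-\tfrac43\theta n\big)\Big).$$

Let $\psi=\log\mu-\alpha\chi(\theta)$, where $\alpha>0$ and $\chi$ is smooth and bounded with $0\le\chi'\le1$. With $a=\alpha\chi'(\theta)$,
$$\tfrac14|v|^2-X\psi=\mu^2D_a-aR^2\mu^{-4},\tag{7}$$
where
$$D_a=\tfrac14t^2+a+a\mu^{-2}Bw\cdot n+h\cdot Z_a,\qquad Z_a=a\big(w-\tfrac43\theta n\big)-\tfrac13n .$$
In each case we choose $\alpha$ so that
$$D_\alpha\ge p(t)-C\varepsilon(1+t^2),\qquad p(t)\ge c(1+t^2),$$
with $c,C>0$ independent of $\varepsilon$ and $R$.

*Case 1.* Since $|w-\frac43\theta n|\le t$, we can take
$$p(t)=(\tfrac14-\alpha\kappa)t^2-(\tfrac\kappa3+\alpha\beta)t+\alpha .$$
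The required bound holds when $(\kappa/3+\alpha\beta)^2<\alpha(1-4\alpha\kappa)$, that is,
$$(\beta^2+4\kappa)\alpha^2-(1-\tfrac23\kappa\beta)\alpha+\tfrac19\kappa^2<0 .$$
The discriminant is $1-\frac43\kappa\beta-\frac{16}9\kappa^3>0$, and $1-\frac23\kappa\beta>0$. So a suitable $\alpha>0$ exists.

*Case 2.* Writing $Z_\alpha=\alpha w-\frac13(1+4\alpha\theta)n$, we find
$$|Z_\alpha|^2\le\alpha^2t^2+\tfrac19\big(1+2\alpha\theta-8\alpha^2\theta^2\big)\le\alpha^2t^2+\tfrac18 .$$
Take $\alpha=2^{-7/3}$ and $p(t)=\frac14t^2+\alpha-\kappa t(\alpha^2t^2+\frac18)^{1/2}$. For $\kappa_2=\sqrt{6\alpha}=\sqrt3\cdot2^{-2/3}$,
$$(\tfrac14t^2+\alpha)^2-\kappa_2^2t^2(\alpha^2t^2+\tfrac18)=(\tfrac18t^2-\alpha)^2\ge0 .$$
Hence $p(t)\ge(1-\kappa/\kappa_2)(\frac14t^2+\alpha)$.

*Case 3.* Here $B=0$ and $Z_\alpha=\alpha(1-\frac43n^2)w-\frac13n$. We have $|n|^{4/3}|1-\frac43n^2|\le\frac13$. This is clear for $n^2\ge\frac34$. For $n^2\le\frac34$, the maximum is attained at $n^2=\frac3{10}$ and is less than $0.27$. With $\alpha=3/(8\kappa)$ we can therefore take
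$$p(t)=\tfrac18t^2-\tfrac\kappa3t+\tfrac3{8\kappa}.$$
Its discriminant is negative exactly when $\kappa^3<27/16$.

*Case 4.* Replace $\log\mu$ by $\varphi/3$ in $\psi$. This removes the term $-n/3$ from $Z_a$ and adds a term $O(|v|)$ to (7). We can take $p(t)=(\frac14-\alpha\kappa)t^2-\alpha\beta t+\alpha$ with $\alpha$ small.

*Conclusion.* Fix $\varepsilon$ small and then $R$, so that $D_\alpha\gtrsim1+t^2$. Since $D_0\ge\frac14t^2-Ct$, there is $t_0$ such that $D_0\gtrsim1+t^2$ for $t\ge t_0$. Choose $\chi$ with $\chi'=1$ on $[-t_0,t_0]$.

As $|\theta|\le t$, we have $a=\alpha$ when $t\le t_0$. As $D_a$ is affine in $a\in[0,\alpha]$, it follows that $D_a\gtrsim1+t^2$ everywhere. Thus (7) is at least $c\rho^2-C$, which also absorbs the extra term in case 4. Finally, $e^\psi\asymp\Lambda$ and $|\nabla_v\psi|\le\alpha$, so Lemma 6 applies. ∎

## 5. Proof of Theorem 1(b)

The averaging and the approximate eigenfunctions used below follow ideas from the theory of evolution semigroups; see [CL].

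### The flow

By (H), $|X_0\rho^2|\lesssim\Lambda^3|v|$. Along an orbit of $Y$ we therefore have
$$|dx/ds|\le1/\rho,\qquad |d\log\rho/ds|\le C,\qquad|\partial_s\log\Gamma_s|\le C .$$
So the flow is complete. It preserves $\rho^2dx\,dv$, because $\rho^2Y$ is divergence free. Moreover
$$\Gamma_{s+t}=\Gamma_t\cdot(\Gamma_s\circ\Psi_t).\tag{8}$$

Given $z_0=(x_0,v_0)$, put $\lambda=\rho(z_0)$ and $\tilde\rho=\rho/\lambda$. Use the volume-preserving coordinates $y=\lambda(x-x_0)$, $w=v/\lambda$. In these coordinates,
$$Y=\tilde\rho^{-2}\big(w\cdot\nabla_y+(\lambda^{-3}F+\lambda^{-2}B_0w)\cdot\nabla_w\big),\qquad|\nabla_{y,w}\tilde\rho|\lesssim1+\tilde\rho^2 .$$
On each shell $A^{-1}\le\tilde\rho\le A$, hypothesis (H) bounds $q$, $\log\tilde\rho$, the coefficients of $Y$, and their gradients, uniformly in $z_0$. Multiplying by a cutoff function of $\tilde\rho$ makes these functions globally Lipschitz.

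For $|s|\le T+1$, orbits starting in a shell stay in a fixed larger shell. Gronwall's lemma therefore gives:

**(U)** For $|s|\le T+1$, the maps $\Psi_s$, $Q_s$ and $\log\Gamma_s$ are Lipschitz in $(y,w)$ on each shell, with constants depending on $A$ and $T$ but not on $z_0$.

### Sufficiency

Let $\psi=\log\rho+T^{-1}\int_0^T\log\Gamma_s\,ds$. Then $e^\psi\asymp\rho$, and $|\nabla_v\psi|\lesssim1/\rho$ by (U). By (8),
$$\psi\circ\Psi_t=\log\rho+Q_t+\frac1T\int_t^{t+T}\log\Gamma_s\,ds .$$
Hence $Y\psi=q+T^{-1}\log\Gamma_T$ almost everywhere. The assumption on $\Gamma_T$ gives
$$\tfrac14|v|^2-X\psi=-T^{-1}\rho^2\log\Gamma_T-B_1v\cdot\nabla_v\psi\ge c\rho^2-C .$$
Lemma 6 and Theorem 1(a) give (ME).

### Necessity

Assume (ME), so that $\|\rho^2u\|\le C_1\|Pu\|$ with $C_1\ge1$. We first show that there are $T$ and $\rho_*$ such that
$$m:=\max\big(\Gamma_T(z_0),\Gamma_{-T}(z_0)\big)\ge2\qquad\text{whenever }\rho(z_0)\ge\rho_*.\tag{9}$$

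Let $L=Y+q$ and $U_sg=(e^{-Q_s}g)\circ\Psi_{-s}$. The $U_s$ form a positivity-preserving group with generator $-L$. Invariance of $\rho^2dx\,dv$ gives
$$\|\rho^2U_sg\|=\|\rho^2\Gamma_sg\|.\tag{10}$$

Fix $\varepsilon=1/(4C_1)$ and $T\ge1$. In the coordinates $(y,w)$, let $g_0\ge0$ be a fixed smooth bump centered at $z_0$, with $g_0(z_0)=1$. By (U), we can choose its radius, depending only on $T$, so that $\frac12\le\tilde\rho\le2$ and $\Gamma_{\pm T}\le2m$ on its support.

Let $\chi(s)=e^{-\varepsilon|s|}$ for $|s|\le T$. Extend $\chi$ linearly to zero at $|s|=T+1$, and by zero beyond. Put
$$g=\int\chi(s)U_sg_0\,ds,\qquad g_1=\int_0^1U_sg_0\,ds .$$
Then $0\le g_1\le e\,g$, and $Lg=\int\chi'(s)U_sg_0\,ds$. Consequently
$$|Lg|\le\varepsilon g+e^{-\varepsilon T}(U_Tg_1+U_{-T-1}g_1).$$
By (8), $\Gamma_T$ and $\Gamma_{-T-1}$ are at most $Cm$ on $\operatorname{supp}g_1$, with $C$ independent of $T$. So (10) yields
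$$\|\rho^2Lg\|\le(\varepsilon+C_2e^{-\varepsilon T}m)\|\rho^2g\|,\tag{11}$$
with $C_2$ independent of $T$ and $z_0$.

By (U), $g$ and $Lg$ are $C_T$-Lipschitz in $(y,w)$. They are supported in the intersection of a fixed shell with a ball of radius $C_T$. Also $g(z_0)\ge c_T$, so $\|\rho^2g\|\ge c_T'\lambda^2$.

Let $u$ be the mollification of $g$ at scale $1/\lambda$ in $(y,w)$. For large $\lambda$, since $L$ has Lipschitz coefficients, we have uniformly
$$u-g=O_T(\lambda^{-1}),\quad Lu-Lg=O_T(\lambda^{-1}),\quad\nabla_wu=O_T(1),\quad\Delta_wu=O_T(\lambda).$$
As $P=\rho^2L+B_1w\cdot\nabla_w-\lambda^{-2}\Delta_w$, the assumed estimate gives
$$\|\rho^2g\|\le C_1\|\rho^2Lg\|+O_T(\lambda).$$
Thus $\|\rho^2g\|\le2C_1\|\rho^2Lg\|$ for $\lambda\ge\rho_*(T)$. With (11), this gives $m\ge e^{\varepsilon T}/(4C_1C_2)$. Choosing $T$ large proves (9).

Now suppose that $\rho(z)\ge2\rho_*$ and $\Gamma_T(z)>1/2$. Put $z_n=\Psi_{nT}z$. We have
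$$\rho(z_{n+1})\ge\Gamma_T(z_n)\rho(z_n),\qquad\Gamma_{-T}(z_{n+1})=1/\Gamma_T(z_n).$$
By (9) and induction, $\Gamma_T(z_n)\ge2$ for all $n\ge1$. So $\rho$ grows exponentially along the forward orbit.

Since $|dx/ds|\le1/\rho$, the position stays bounded. Since $\big|d|v|/ds\big|\le|F|/\rho^2$, so does the velocity. This contradicts the growth of $\rho$. Hence $\Gamma_T\le1/2$ on $\{\rho\ge2\rho_*\}$. ∎

## 6. Proof of Theorem 3

**(a)** Put $k=\kappa/3$. By assumption, $\omega=16k^3e_1+4k\beta e_2$ is a unit vector. By smoothing the corners of $k\operatorname{dist}(t,4\mathbb Z)$, choose a smooth $r>0$ with $|r'|\le k$ and
$$r(t)=k(4j-t)\qquad\text{for }1/j\le4j-t\le1,\quad j\ge2.$$
Set
$$F=r(x_1)^{-3}\omega,\qquad B=B_0=-\beta r(x_1)^{-2}J .$$
Then (H) holds with the prescribed $\kappa,\beta$. If $\beta=0$, then $F$ is a gradient and $B=0$.

Write $\ell=4j-x_1\in[1/j,1]$. Motion along the $x_1$-axis with $v=(4/\ell)e_1$ is a classical trajectory, because
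$$\dot v_1=16\ell^{-3}=F_1,\qquad F_2=4\beta k^{-2}\ell^{-3}=-(Bv)_2 .$$
Along it, $\exp(-\frac14\int|v|^2dt)=\ell_{\rm end}/\ell_{\rm start}$ and $|d\log\ell/ds|\le\frac14$.

Let $z_j$ be the point with $\ell=j^{-1/2}$. For fixed $T$ and large $j$, its orbit stays in $1/j\le\ell\le1$ up to time $T$. Since $\ell\rho\to(k^{-2}+16)^{1/2}$ as $\ell\to0$,
$$\Gamma_T(z_j)=\frac{(\ell\rho)_{\rm end}}{(\ell\rho)_{\rm start}}\longrightarrow1,\qquad\rho(z_j)\to\infty .$$
By Theorem 1(b), (ME) fails.

**(b)** For large $L$, let $b=\varepsilon\langle L\rangle^\delta$ and $v_0=-(L/b)e_2$. Take
$$u_L=g(x-Le_1)\,g(v-v_0),$$
with $g\in C_c^\infty$ radial and normalized in $L^2$. On the support of $u_L$,
$$F+Bv=bJ(v-v_0)+O(1+|v_0|),\qquad J(v-v_0)\cdot\nabla_vu_L=0 .$$
Hence $\|Pu_L\|\lesssim1+|v_0|^2\lesssim L^{2-2\delta}$, whereas $\|\Lambda^2u_L\|\asymp L^{2/3}$. So (ME) fails.

If $\delta=1$, the normalized functions $u_L$ tend weakly to zero while $Pu_L$ stays bounded. This excludes compactness of the resolvent.

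**(c)** Let $\lambda\to\infty$ and $\sigma=\lambda^{1+3\varepsilon/4}$. Substitute
$$x_1=\lambda^3+y_1/\lambda,\qquad v_1=\lambda w_1,\qquad x_2=y_2/\sigma^3,\qquad v_2=w_2/\sigma,$$
and leave the other variables unchanged. On compact sets, $B=(\sigma/\lambda)(y_2+o(1))J$. With locally uniform convergence of coefficients,
$$\sigma^{-2}P\to w_2\partial_{y_2}+w_1y_2\partial_{w_2}-\partial_{w_2}^2,\qquad\sigma^{-2}\Delta_v\to\partial_{w_2}^2 .$$
Suppose (ME) holds. Pass to the limit, and then concentrate the parameter $w_1$ at $1$. This gives
$$\|\partial_w^2g\|\le C\|(w\partial_y+y\partial_w-\partial_w^2)g\|$$
for $g\in C_c^\infty(\mathbb R^2)$, hence for all Schwartz functions $g$.

After Fourier transformation, the operator on the right is $-\xi\partial_\eta-\eta\partial_\xi+\eta^2$. On $\{\eta>\xi\}$ use the coordinates $(t,a)$ given by
$$\eta=e^t+ae^{-t},\qquad\xi=-e^t+ae^{-t}.$$
The Jacobian is constant, and the operator becomes $\partial_t+\eta^2$. Concentrating at $a=0$ gives
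$$\|e^{2t}f\|\le C\|(\partial_t+e^{2t})f\|,\qquad f\in C_c^\infty(\mathbb R).$$
Take $f=\zeta(t/N)\exp(-e^{2t}/2)$, with $\zeta\in C_c^\infty$ and $\zeta(0)=1$. As $N\to\infty$, the right side is $O(N^{-1/2})$, while the left side has a positive limit. This is a contradiction. ∎

## 7. Compactness of the resolvent

### Proof of Theorem 4

We use a bounded multiplier, in the spirit of [L2]. Fix $M\ge2$. For large $|x|$ put
$$G=MF/|F|^2,\qquad\psi=-\arctan(v\cdot G).$$
By hypothesis, $|G|$, $|DG|$ and $|B||G|$ tend to zero at infinity. We have $|\nabla_v\psi|\le|G|$ and
$$-X\psi=\frac{M+Bv\cdot G+v\cdot(DG)v}{1+(v\cdot G)^2}\ge M-\big(M|G|^2+|DG|\big)|v|^2-|B||G||v| .$$
So there is $R$ such that $\frac14|v|^2-X\psi-|\nabla_v\psi|^2\ge M-1$ for $|x|>R$. By (1),
$$(M-1)\|u\|\le e^\pi\|Pu\|$$
whenever $u$ is supported in $|x|>R$.

Choose $\zeta\in C_c^\infty(\mathbb R^d_x;[0,1])$ equal to $1$ near $\{|x|\le R\}$, with $|\nabla\zeta|\le1$. By (2),
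$$\|P(\zeta u)\|+\|P((1-\zeta)u)\|\le C\|Pu\|,$$
with $C$ independent of $M$. Using Lemma 7, we get $\|(1-\zeta)\overline P^{-1}\|\le C/(M-1)$.

The fields are bounded on $\operatorname{supp}\zeta$. Thus (3) gives $\|P_0(\zeta u)\|\le C_M\|Pu\|$, where $P_0$ is the operator with zero fields. Theorem 1(a) for $P_0$ and Rellich's theorem show that $\zeta\overline P^{-1}$ is compact. Letting $M\to\infty$, we see that $\overline P^{-1}$ is a norm limit of compact operators. ∎

### Proof of Theorem 5

The idea is that a first integral of the classical flow is annihilated by $X$, and this remains true when the potential is compressed in $x$. The velocity part of $P$ does not see the compression.

*Step 1: a model potential.* We construct $U\in C^\infty(\mathbb R^d)$, equal to $y_1$ outside a compact set, and a nonzero $g\in C_c^\infty(\mathbb R^{2d})$ such that
$$(w\cdot\nabla_y-\nabla U\cdot\nabla_w)g=0.\tag{12}$$
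For $d\ge2$, $U$ will have no critical point.

If $d=1$, take $U=y^2/2$ near $0$, and let $g$ be a radial bump in $(y,w)$ with small support.

If $d\ge2$, let $W=\frac12(|y|^2+3y_2^2)$. Its Hamiltonian flow is $2\pi$-periodic. The orbit $y(t)=(\cos t,\cos2t,0,\dots,0)$ lies in $\Omega=\mathbb R^d\setminus[0,\infty)e_2$. Let $\Pi$ be stereographic projection from $e_2$. Then
$$\Theta(y)=\big(W(y),\Pi(y/|y|)\big)$$
is a diffeomorphism from $\Omega$ onto $(0,\infty)\times\mathbb R^{d-1}$. After reflecting the last coordinate if necessary, it preserves orientation. Every compact subset of an open half-space lies in the interior of a closed ball contained in that half-space. So the orbit lies in the interior of a smoothly embedded closed ball $D\subset\Omega$.

The disc theorem ([Pa]; [Hi, Chapter 8]) says that any two orientation-preserving embeddings of a closed $d$-ball in $\mathbb R^d$ differ by a compactly supported diffeomorphism of $\mathbb R^d$. Hence there is a diffeomorphism $\Phi$ equal to $\Theta$ on $D$ and to the identity outside a compact set.

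Let $U$ be the first component of $\Phi$. Then $U=W$ on $D$, $U=y_1$ outside a compact set, and $\inf|\nabla U|>0$. Take a nonnegative bump with small support at a phase-space point of the orbit, and average it over one period of the flow of $W$. The resulting $g$ is supported over the interior of $D$ and satisfies (12).

*Step 2: inserting small copies.* Fix $E\ge1$, and put $L_j=4j$, $a_j=L_je_1$ and $\tilde U=U-y_1$. Let $\zeta\in C_c^\infty(\{|x|<2\})$ equal $1$ for $|x|\le1$. Define
$$V(x)=\frac{|x|^2}2+\sum_{j\ge j_0}\Big[E\,\tilde U\Big(\frac{L_j(x-a_j)}E\Big)-\zeta(x-a_j)\frac{|x-a_j|^2}2\Big].$$
Here $j_0$ is so large that the $j$th copy of $\tilde U$ is supported in $|x-a_j|<1$. Then $V$ is smooth, and $V-|x|^2/2$ is bounded.

For $|x-a_j|\le1$ we have
$$V=\tfrac12L_j^2+E\,U(y),\qquad y=L_j(x-a_j)/E .$$
Outside these balls, $D^2V$ is bounded and $\nabla V=x+O(1)$. Inside them, if $d\ge2$, then $|\nabla V|\ge cL_j$ and $|D^2V|\le CL_j^2/E$, with $c,C$ depending only on $U$. Taking $E$ large gives the additional assertions of the theorem.

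*Step 3: the resolvent of $\overline K$ is not compact.* For large $j$ let
$$u_j(x,v)=g\big(L_j(x-a_j)/E,\ v/\sqrt E\big).$$
With $w=v/\sqrt E$, on the support of $u_j$ we have
$$X=L_jE^{-1/2}(w\cdot\nabla_y-\nabla U\cdot\nabla_w).$$
So $Xu_j=0$ by (12), and
$$\frac{\|Pu_j\|}{\|u_j\|}=\frac{\|(-E^{-1}\Delta_w+\frac E4|w|^2)g\|}{\|g\|}$$
is independent of $j$. The $u_j$ have disjoint supports, so $\overline P^{-1}$ is not compact.

*Step 4: the resolvent of the Witten Laplacian is compact.* Under $f=e^{-V/2}h$, its quadratic form becomes $\int|\nabla h|^2e^{-V}dx$ on $L^2(e^{-V}dx)$. Since $V-|x|^2/2$ is bounded, both the form norm and the $L^2$ norm are equivalent to their Gaussian counterparts, as in the Holley–Stroock perturbation argument. The Gaussian form domain embeds compactly in Gaussian $L^2$, because the harmonic oscillator has compact resolvent. The same therefore holds for $V$. ∎

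## References

[ABL] P. Alphonse, J.-M. Bouclet, M. Léautaud, *Short-time parametrix for the Fokker–Planck semigroup and applications*, arXiv:2607.13814.

[BS] M. Ben Said, *Global subelliptic estimates for Kramers–Fokker–Planck operators with some class of polynomials*, arXiv:1812.06645; *Kramers–Fokker–Planck operators with homogeneous potentials*, arXiv:1905.07151.

[Bo] F. Bouchut, *Hypoelliptic regularity in kinetic equations*, J. Math. Pures Appl. 81 (2002).

[CL] C. Chicone, Y. Latushkin, *Evolution Semigroups in Dynamical Systems and Differential Equations*, AMS, 1999.

[HK] B. Helffer, Z. Karaki, *Maximal estimates for the Kramers–Fokker–Planck operator with electromagnetic field*, arXiv:2010.16175.

[HN] B. Helffer, F. Nier, *Hypoelliptic Estimates and Spectral Theory for Fokker–Planck Operators and Witten Laplacians*, Lecture Notes in Math. 1862, Springer, 2005.

[Hi] M. W. Hirsch, *Differential Topology*, Springer, 1976.

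[L1] W.-X. Li, *Global hypoellipticity and compactness of resolvent for Fokker–Planck operator*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012), 789–815.

[L2] W.-X. Li, *Compactness criteria for the resolvent of the Fokker–Planck operator*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 18 (2018), 119–143.

[LZ] W.-X. Li, J. Zeng, *Weighted and maximally hypoelliptic estimates for the Fokker–Planck operator with electromagnetic fields*, arXiv:2012.10561.

[Pa] R. S. Palais, *Extending diffeomorphisms*, Proc. Amer. Math. Soc. 11 (1960), 274–277.
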